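\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\numberwithin{equation}{section}

\begin{document}

\title[Relative property (T) and uniform convexity]{Relative property (T), uniform convexity and the Margulis expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The relative property (T) of $\R^2\rtimes\SL(2,\R)$ and $\Z^2\rtimes\SL(2,\Z)$ is known to persist for isometric representations on $L^p$-spaces. We show that it fails for uniformly convex Banach spaces, and that both groups act properly by affine isometries on such a space. More generally, a connected linear Lie group has such an action exactly when its Levi factor has no simple factor of real rank two or more.

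The same construction embeds the Margulis expanders coarsely into a uniformly convex Banach space. Hence they are not super-expanders.
\end{abstract}
\maketitle

\section{Introduction}

A unitary representation of $\R^2\rtimes\SL(2,\R)$ with almost invariant vectors has a nonzero vector fixed by $\R^2$. This \emph{relative property (T)} underlies Kazhdan's theorem on groups of higher rank \cite{Ka} and Margulis' explicit construction of expanders \cite{Ma}. Bader, Furman, Gelander and Monod \cite{BFGM} extended it to $L^p$-spaces, $1<p<\infty$. It is the one step in their fixed point theorem for groups of higher rank which they could not carry out for all uniformly convex spaces. Fixed point theorems for such spaces were later obtained by other routes, notably by Lafforgue \cite{La}, Oppenheim \cite{Op}, and de~Laat and de~la~Salle \cite{LS}. To our knowledge it has remained open whether the relative property itself holds for uniformly convex spaces, and whether Margulis' graphs are expanders with respect to them. We answer both questions in the negative.

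\begin{defi}
A locally compact group has the \emph{uniformly convex Haagerup property} if it has an isometric representation on a uniformly convex Banach space which has almost invariant vectors and whose matrix coefficients vanish at infinity.
\end{defi}

With Hilbert spaces in place of uniformly convex spaces, this is the Haagerup property. As in that case, it yields a proper affine isometric action (Lemma~\ref{lem:sequence}).

\begin{thmA}\label{thm:SL2}
The groups $\R^2\rtimes\SL(2,\R)$ and $\Z^2\rtimes\SL(2,\Z)$ have the uniformly convex Haagerup property. In particular, each of them has an isometric representation on a uniformly convex space with almost invariant vectors and no nonzero $\Z^2$-fixed vector, and each acts properly by affine isometries on a uniformly convex space.
\end{thmA}

Proper affine isometric actions on reflexive spaces exist for all second countable locally compact groups \cite{BG}, \cite{HP}, and there are very general constructions of uniformly Lipschitz actions on $\ell^1$ \cite{GVZ}. These constructions apply to $\SL(3,\Z)$, so they cannot give uniform convexity. In the other direction, Haagerup and Knudby \cite[Theorem~D]{HK} showed that the groups in Theorem~\ref{thm:SL2} have no bounded net of Herz--Schur multipliers vanishing at infinity and tending to $1$. Our representation space is therefore not isomorphic to a Hilbert space.

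\begin{defi}[\cite{MN}]
Let $(X_n)$ be finite connected graphs of bounded degree with $|X_n|\to\infty$. They are \emph{super-expanders} if for every uniformly convex space $E$ there is $C$ such that
\begin{align}\label{eq:poincare}
\frac1{|X_n|^2}\sum_{x,y}\|F(x)-F(y)\|^2\leq\frac{C}{|X_n|}\sum_{x\sim y}\|F(x)-F(y)\|^2
\end{align}
for all $n$ and all $F\colon X_n\to E$. They \emph{embed coarsely} into $E$ if there are $1$-Lipschitz maps $F_n\colon X_n\to E$ and a function $\omega$ tending to infinity with $\|F_n(x)-F_n(y)\|\geq\omega(d(x,y))$ for all $n,x,y$.
\end{defi}

A coarse embedding into $E$ rules out \eqref{eq:poincare}. Fix a finite symmetric set $\Sigma\subseteq\Z^2\rtimes\SL(2,\Z)$ which generates a subgroup of finite index containing $\Z^2$. The \emph{Margulis expanders} are the graphs $X_n=(\Z/n\Z)^2$ in which $x$ is joined to $sx$ for $s\in\Sigma$. The freedom in the choice of $\Sigma$ covers the usual variants \cite{Ma}, \cite{GG}.

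\begin{thmA}\label{thm:Margulis}
The Margulis expanders embed coarsely into a uniformly convex Banach space. In particular, they are not super-expanders.
\end{thmA}

In contrast, the finite quotients of $\SL(3,\Z)$ give super-expanders \cite{Op}, and all expanders satisfy \eqref{eq:poincare} when $E$ is uniformly curved in the sense of Pisier \cite{Pi10}.

Theorem~\ref{thm:SL2} is a special case of the following classification.

\begin{thmA}\label{thm:Lie}
Let $G$ be a connected Lie group whose Levi factor has finite center, for instance a connected linear Lie group. The following are equivalent.
\begin{enumerate}
\item All simple factors of the Levi factor have real rank at most one.
\item $G$ has the uniformly convex Haagerup property.
\item $G$ acts properly by affine isometries on a uniformly convex Banach space.
\end{enumerate}
\end{thmA}

The implication (3)$\Rightarrow$(1) follows from \cite{LS}. The new part is (1)$\Rightarrow$(2), which needs no assumption on the center. Proper actions on $L^p$-spaces were known for simple groups of real rank one \cite{CTV} and for hyperbolic groups \cite{Yu}. Condition (1) also characterizes the Approximation Property (AP) \cite{HKL}. The AP is stable under extensions \cite{HKr}, while the Haagerup property and the weak Haagerup property are not. Theorem~\ref{thm:Lie} rests on a stability result of this kind.

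\begin{thmA}\label{thm:extension}
Let $N$ be an open normal subgroup of a second countable locally compact group $G$, and suppose that $G/N$ is amenable or word hyperbolic. If $N$ has the uniformly convex Haagerup property, then so does $G$.
\end{thmA}

Our argument has a parallel in the proof of \cite[Theorem~D]{HK}. There a multiplier is restricted to an amenable subgroup, where it turns out to be a coefficient of the regular representation. This qualitative fact allows an inequality for compactly supported functions to be carried over to the multiplier, although the approximating functions obey no uniform bound. We take a similar step to build representations instead of excluding them. The inequality that we carry over is a convexity inequality, known at first only for functions supported on at most $m$ points. The qualitative input is domination by a representation induced from $N$, with a constant $D$ over which we have no control. This suffices because $m$ can be chosen after $D$ (Proposition~\ref{prop:gluing}).

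Several other tools are borrowed. The passage to small supports is Maurey's sampling argument \cite{Pi81}, and the use of interpolation to obtain uniform convexity is in the spirit of \cite{Pi10}. In Section~\ref{sec:hyperbolic} we combine $\ell^q$-estimates for large $q$, as in \cite{Yu}, with the holomorphic families and analytic continuation familiar from weak amenability \cite{dCH}, \cite{PS}, \cite{Oz}.

\section{Preliminaries}

Banach spaces are complex, locally compact groups are second countable, and representations and actions are continuous. We equip each locally compact group with a compatible proper left invariant metric (see \cite{HP}) and write $|g|=d(e,g)$.

For a set $X$, let $\C[X]$ be the space of finitely supported functions on $X$, and put $\la\phi,f\ra=\sum_x\phi(x)f(x)$. The Hausdorff completion of $\C[X]$ for a seminorm $p$ is denoted $E_p$.

For a pair $u=(f,g)$ of vectors and a seminorm $p$ we write
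$$
p(u)=\big(p(f)^2+p(g)^2\big)^{1/2},\qquad Wu=\Big(\frac{f+g}2,\frac{f-g}2\Big).
$$
Let $\kappa(p)$ be the least constant such that $p(Wu)\leq\kappa(p)p(u)$ for all $u$. Thus $2\kappa(p)^2$ is the von Neumann--Jordan constant. We always have $\kappa(p)\leq1$, and $\kappa(p)\leq2^{-1/2}$ if $p$ is Hilbertian. An upper bound on $\kappa$ is preserved by composition with linear maps, by $\ell^2$-sums and $L^2$-integrals, and by quotients.

If $p(u)=\sqrt2$ and $p(Wu)$ is close to $\sqrt2$, then $f$, $g$ and $(f\pm g)/2$ all have seminorm close to $1$. So a uniformly convex space has $\kappa<1$, with a bound depending only on its modulus of convexity. Conversely, a space with $\kappa<1$ is uniformly non-square, and the following holds.

\begin{thm}[{\cite{Ja}, \cite{En}, \cite[Proposition~2.3]{BFGM}}]\label{thm:renorm}
Let $E$ be a Banach space with $\kappa(E)<1$ on which a group acts by linear isometries. Then $E$ has an equivalent invariant norm which is uniformly convex.
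\end{thm}

Let $h\leq\|\cdot\|_1$ be a seminorm on $\C[X]$. Let $Y$ be the image of the natural contraction $\ell^1(X)\to E_h$, with the quotient norm. We denote by $\hat h(f)$ the norm of the image of $f$ in the complex interpolation space $[Y,E_h]_{1/2}$. A permutation of $X$ which preserves $h$ also preserves $\hat h$.

\begin{lem}\label{lem:hat}
The seminorm $\hat h$ has the following properties.
\begin{enumerate}
\item $h(f)\leq\hat h(f)\leq(\|f\|_1h(f))^{1/2}$, and $\kappa(\hat h)\leq\kappa(h)^{1/2}$.
\item If a seminorm $\rho$ satisfies $\rho\leq a\|\cdot\|_1$ and $\rho\leq bh$, then $\rho\leq\sqrt{ab}\,\hat h$.
\item If $T\colon\C[X]\to\C^l$ is linear, $\|Tf\|_1\leq a\|f\|_1$ and $\|Tf\|_\infty\leq h(f)$, then $\|Tf\|_2\leq\sqrt a\,\hat h(f)$.
\item If $h\leq D\|\cdot\|_r$ with $1<r\leq2$, then $\hat h\leq\sqrt D\,\|\cdot\|_{2r/(r+1)}$.
\end{enumerate}
\end{lem}
\begin{proof}
All statements are instances of the interpolation theorem \cite[Chapters~4--5]{BL}. For the bound on $\kappa$, interpolate $W$ on $Y\oplus_2Y$ and $E_h\oplus_2E_h$. In (2) and (3), the maps to $E_\rho$ and $\C^l$ extend to $E_h$, and the first hypothesis bounds their norms on $Y$. In (4), interpolate $\ell^1(X)\to Y$ and $\ell^r(X)\to E_h$.
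\end{proof}

Let $G$ be a locally compact group. We call a left invariant seminorm $p$ on $\C[G]$ \emph{mixing} if $p(\delta_g-\delta_e)\to0$ as $g\to e$, and $\delta_g\to0$ weakly in $E_p$ as $g\to\infty$. Left translation is then an isometric representation on $E_p$ whose coefficients vanish at infinity.

\begin{lem}\label{lem:mixing}
If $h\leq\|\cdot\|_1$ is mixing, then so is every left invariant seminorm $p$ which is bounded by a multiple of $\hat h$.
\end{lem}
\begin{proof}
Continuity follows from Lemma~\ref{lem:hat}(1). If the second condition failed, there would be $\ell\in E_p^*$ and $g_i\to\infty$ with $\operatorname{Re}\ell(\delta_{g_i})\geq1$. By Mazur's theorem, some convex combinations of the $\delta_{g_i}$ tend to $0$ for $h$. By Lemma~\ref{lem:hat}(1) they tend to $0$ for $p$, which is absurd.
\end{proof}

\begin{defi}
A \emph{Haagerup sequence} for $G$ is a sequence $(p_k)$ of mixing seminorms such that
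$$
\sup_k\kappa(p_k)<1,\qquad p_k(\delta_e)=1,\qquad p_k(\delta_g-\delta_e)\to0\ \text{ uniformly on compact sets}.
$$
When $G$ is discrete and $1<r\leq2$, the sequence is \emph{$r$-dominated} if $p_k\leq D_k\|\cdot\|_r$ for some finite constants $D_k$. No bound on the $D_k$ is required.
\end{defi}

\begin{lem}\label{lem:sequence}
The group $G$ has the uniformly convex Haagerup property if and only if it has a Haagerup sequence. In that case it acts properly by affine isometries on a uniformly convex space.
\end{lem}
\begin{proof}
Given a representation $\pi$ as in the definition, with almost invariant unit vectors $\xi_k$, take $p_k(f)=\|\pi(f)\xi_k\|$.

Conversely, let $(p_k)$ be a Haagerup sequence. We may assume that $p_k(\delta_g-\delta_e)\leq2^{-k}$ for $|g|\leq k$. The representation on the $\ell^2$-sum $E$ of the $E_{p_k}$ has almost invariant vectors, and its coefficients vanish at infinity. The formula $b(g)=(\delta_g-\delta_e)_k$ defines a continuous cocycle in $E$. It is proper, because weak convergence gives $\liminf_{g\to\infty}p_k(\delta_g-\delta_e)\geq1$ for every $k$. Now apply Theorem~\ref{thm:renorm}.
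\end{proof}

\section{Seminorms defined on small sets}

In this section we show that approximately compatible seminorms on the small subsets of a set can be glued with little loss of convexity, provided that they are dominated by a global seminorm. We then describe the families to which this will be applied.

\subsection{Gluing}

\begin{lem}[\cite{Pi81}]\label{lem:Maurey}
Let $\kappa(h)\leq c$, and let $Z$ be a random vector with finitely many values and $h(Z)\leq A$. The mean $\bar Z$ of $2^k$ independent copies of $Z$ satisfies $\E\,h(\bar Z-\E Z)\leq2c^kA$.
\end{lem}
\begin{proof}
If $U,U'$ are independent, symmetric and identically distributed, then $(U\pm U')/2$ have the same law. Hence $\E\,h((U+U')/2)^2\leq c^2\,\E\,h(U)^2$. Apply this $k$ times, starting from the difference of two independent copies of $Z$, and use Jensen's inequality.
\end{proof}

\begin{prop}\label{prop:gluing}
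Given $0<c<1$, $D\geq1$ and $\epsilon>0$, there are $m\geq2$ and $\eta>0$ with the following property. Let $X$ be a set and $h\leq\|\cdot\|_1$ a seminorm on $\C[X]$ with $\kappa(h)\leq c$. Suppose that each $S\subseteq X$ with $|S|\leq m$ is given a seminorm $M_S$ on $\C[S]$ such that
\begin{enumerate}
\item[(a)] $\kappa(M_S)\leq c$,
\item[(b)] $|M_S(f)-M_T(f)|\leq\eta\|f\|_1$ for $f\in\C[S\cap T]$,
\item[(c)] $M_S(f)\leq Dh(f)+\eta\|f\|_1$ for $f\in\C[S]$.
\end{enumerate}
Then there is a seminorm $p\leq(D+\epsilon)\hat h$ on $\C[X]$ with $\kappa(p)\leq\sqrt c+\epsilon$ and
$$
|p(f)-M_S(f)|\leq\epsilon\|f\|_1\quad\text{whenever }|S|\leq2,\ f\in\C[S].
$$
It is invariant under every permutation of $X$ which preserves $h$ and the family $(M_S)$.
\end{prop}
\begin{proof}
Put $\beta=\epsilon/2$. Choose $0<\gamma\leq\beta$ with $4\sqrt{\gamma D}\leq\epsilon\beta$, and then $k\geq1$ with $2Dc^k\leq\gamma/2$. Set
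$$
\eta=\gamma/4,\qquad s=2^{k+1},\qquad m=(2^k+1)s.
$$
Define
$$
L(f)=\inf\Big\{Dh(f_0)+\sum_{i\geq1}\big(M_{S_i}(f_i)+\gamma\|f_i\|_1\big)\Big\},
$$
where the infimum runs over all finite decompositions $f=f_0+\sum_{i\geq1}f_i$ with $f_0\in\C[X]$, $f_i\in\C[S_i]$ and $|S_i|\leq s$. Then $L$ is a seminorm and $L\leq Dh$.

\emph{Step 1.} We claim that
\begin{align}\label{eq:LM}
|L(f)-M_S(f)|\leq\gamma\|f\|_1\quad\text{if }|S|\leq s,\ f\in\C[S].
\end{align}
The upper bound on $L(f)$ is clear. For the lower bound, fix a decomposition of $f$ and put $A=\sum_{i\geq1}\|f_i\|_1$. Let $Z=Af_i/\|f_i\|_1$ with probability $\|f_i\|_1/A$, so that $\E Z=f-f_0$. (If $A=0$, take $Z=0$ with empty support.) Draw $2^k$ independent copies $Z_l$, with indices $i_l$ and mean $\bar Z$. The union $T$ of $S$ and the sets $S_{i_l}$ has at most $m$ points. By (b) and (c),
\begin{align*}
M_S(f)&\leq M_T(\bar Z)+M_T(f-\bar Z)+\eta\|f\|_1\\
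&\leq2^{-k}\sum_lM_{S_{i_l}}(Z_l)+Dh(f-\bar Z)+2\eta A+2\eta\|f\|_1.
\end{align*}
Taking expectations and using Lemma~\ref{lem:Maurey}, we get
$$
M_S(f)\leq\sum_{i\geq1}M_{S_i}(f_i)+Dh(f_0)+(2Dc^k+2\eta)A+2\eta\|f\|_1.
$$
Since $2Dc^k+2\eta\leq\gamma$, this proves \eqref{eq:LM}.

\emph{Step 2.} Let $f\in\C[X]$. Apply Lemma~\ref{lem:Maurey} to the random vector which equals $\|f\|_1\frac{f(x)}{|f(x)|}\delta_x$ with probability $|f(x)|/\|f\|_1$. We obtain $f'$, supported on at most $2^k$ points, with $\|f'\|_1\leq\|f\|_1$ and $L(f-f')\leq\gamma\|f\|_1$. Doing this to both entries of a pair $u$ gives a pair $u'$ in some $\C[S]$ with $|S|\leq s$. By \eqref{eq:LM} and (a),
\begin{align}\label{eq:almost}
L(Wu)\leq M_S(Wu')+2\gamma\|u\|_1\leq cM_S(u')+2\gamma\|u\|_1\leq cL(u)+4\gamma\|u\|_1.
\end{align}

\emph{Step 3.} We now absorb the error term. If $u=u_0+u_1$, then \eqref{eq:almost} for $u_0$ and the bound $L\leq Dh$ give
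$$
L(Wu)\leq cL(u_0)+4\gamma\|u_0\|_1+L(u_1)\leq cL(u)+4\gamma\|u_0\|_1+2Dh(u_1).
$$
By Lemma~\ref{lem:hat}(2), the seminorm $\rho(f)=\inf_{f=f_0+f_1}(4\gamma\|f_0\|_1+2Dh(f_1))$ is at most $\sqrt{8\gamma D}\,\hat h$. So for $u=(f,g)$,
$$
L(Wu)\leq cL(u)+\rho(f)+\rho(g)\leq cL(u)+4\sqrt{\gamma D}\,\hat h(u)\leq cL(u)+\epsilon\beta\hat h(u).
$$
Put $p=(L^2+\beta^2\hat h^2)^{1/2}$. As $\kappa(\hat h)\leq\sqrt c$, the triangle inequality in $\R^2$ yields
$$
p(Wu)\leq\sqrt c\,p(u)+\epsilon\beta\hat h(u)\leq(\sqrt c+\epsilon)p(u).
$$
The remaining estimates follow from \eqref{eq:LM}, $L\leq p\leq L+\beta\hat h$ and $h\leq\hat h\leq\|\cdot\|_1$. The invariance is clear from the formulas for $L$ and $p$.
\end{proof}

\subsection{Clusters}

Let $X$ be a metric space, and let $R_1,\dots,R_{J+1}$ be positive numbers with $R_{j+1}\geq2R_j$. Suppose that $\mu(f)$ is defined for every $f\in\C[X]$ whose support has diameter at most $R_J$. We assume that $\mu(\delta_x)=1$ for all $x$, and that $\mu$ is a seminorm with $\kappa\leq c$ on $\C[C]$ for every set $C$ of diameter at most $R_J$.

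Call $j\in\{1,\dots,J\}$ \emph{good} for a finite set $S$ if no distance between points of $S$ lies in $(R_j,R_{j+1}]$. The relation $d(x,y)\leq R_j$ is then an equivalence relation on $S$. Let $\mathcal P_j(S)$ be its set of classes, and define
\begin{align}\label{eq:MS}
M_S(f)^2=\frac1J\sum_{j\text{ good for }S}\ \sum_{C\in\mathcal P_j(S)}\mu(f1_C)^2,\qquad f\in\C[S].
\end{align}

\begin{lem}\label{lem:clusters}
If $J\geq m^2/\eta^2$, then the seminorms \eqref{eq:MS} with $|S|\leq m$ satisfy {\rm(a)} and {\rm(b)} of Proposition~\ref{prop:gluing}. Moreover, $M_{\{x\}}(\delta_x)=1$ and
$$
M_{\{x,y\}}(\delta_x-\delta_y)=\begin{cases}\mu(\delta_x-\delta_y)&\text{if }d(x,y)\leq R_1,\\ \sqrt2&\text{if }d(x,y)>R_{J+1}.\end{cases}
$$
\end{lem}
\begin{proof}
Only (b) needs an argument. Each pair of points spoils at most one index, so all but at most $m^2$ indices are good for both $S$ and $T$. For these, the inner sums in \eqref{eq:MS} agree on $\C[S\cap T]$. Every inner sum is at most $\|f\|_1^2$. Hence $|M_S(f)^2-M_T(f)^2|\leq m^2J^{-1}\|f\|_1^2\leq\eta^2\|f\|_1^2$.
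\end{proof}

\section{Hyperbolic groups}\label{sec:hyperbolic}

This section provides the seminorms on the quotient group in Theorem~\ref{thm:extension}.

\begin{prop}\label{prop:hyperbolic}
A countable group $\Gamma$ which is amenable or word hyperbolic has a $2$-dominated Haagerup sequence.
\end{prop}

If $\Gamma$ is amenable, take $p_k(f)=\|f*\zeta_k\|_2$, where the $\zeta_k$ are finitely supported, almost invariant unit vectors. For the rest of the section $\Gamma$ is a non-elementary hyperbolic group.

\subsection{Preparations}

Fix a finite symmetric generating set $\Sigma$ with word metric $d_w$. Edges and geodesics refer to the Cayley graph. Let $d$ be the Green metric of the simple random walk, with Gromov product $(x|y)_o=\frac12(d(o,x)+d(o,y)-d(x,y))$. We use only the following facts about it.

\begin{thm}[\cite{BHM}, \cite{NS}]\label{thm:Green}
The metric $d$ is left invariant, and there are $\lambda,C_0,a>0$ such that
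\begin{enumerate}
\item $\lambda^{-1}d_w\leq d\leq\lambda d_w$,
\item $d(x,y)+d(y,x')\leq d(x,x')+C_0$ if $y$ lies on a geodesic from $x$ to $x'$,
\item $e^{-a(x|y)_o}\leq e^{-a(x|v)_o}+e^{-a(v|y)_o}$ for all $o,x,y,v\in\Gamma$.
\end{enumerate}
\end{thm}

Put $\phi_z=e^{-zd(e,\cdot)}$. Fix $T>1$ such that $\phi_t\in\ell^2(\Gamma)$ for $t>T-1$, and fix $q\geq2$ with $e^{aq/\lambda}>|\Sigma|$. Let
$$
\Omega=\{z\in\C:|\operatorname{Im}z|<\operatorname{Re}z<T\}.
$$
For $z\in\Omega$ with $t=\operatorname{Re}z$, a point $o\in\Gamma$ and a function $u\colon\Gamma\to\C$, define
$$
\nabla_ou(x,y)=u(y)-e^{-z(d(o,y)-d(o,x))}u(x)
$$
on oriented edges $(x,y)$, and
$$
\|u\|_{(o)}^q=|u(o)|^q+t^{1-q}\|\nabla_ou\|_q^q.
$$
Below, $C$ denotes constants which do not depend on $z$, on $u$ or on the points of $\Gamma$ involved.

\begin{lem}\label{lem:basepoint}
We have $\|u\|_{(o')}\leq C\|u\|_{(o)}$ for all $o,o'\in\Gamma$ and $z\in\Omega$.
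\end{lem}
\begin{proof}
Assume $\|u\|_{(o)}\leq1$, so that $|u(o)|\leq1$ and $\|\nabla_ou\|_q\leq t^{1-1/q}$. Along any edge path $y_0,\dots,y_k$,
\begin{align}\label{eq:telescope}
u(y_k)=e^{-z(d(o,y_k)-d(o,y_0))}u(y_0)+\sum_{i=1}^ke^{-z(d(o,y_k)-d(o,y_i))}\nabla_ou(y_{i-1},y_i).
\end{align}
Let $o=x_0,\dots,x_l=o'$ be a geodesic. By Theorem~\ref{thm:Green}(1) and (2),
$$
|u(x_k)|\leq Ce^{-tk/\lambda}+C\sum_{i=1}^ke^{-t(k-i)/\lambda}|\nabla_ou(x_{i-1},x_i)|.
$$
The inequalities of H\"older and Young give, respectively,
\begin{align}\label{eq:Hardy}
|u(o')|\leq C\qquad\text{and}\qquad\sum_k|u(x_k)|^q\leq C/t.
\end{align}

Let $A_n$ be the set of points at word distance $n$ from the geodesic. For $x\in A_n$ choose a nearest point $x_k$ and a geodesic $[x_k,x]$. By hyperbolicity, $[x_k,x]$ lies within bounded distance of the geodesics from $o$ to $x$ and from $o'$ to $x$. Hence
\begin{align}\label{eq:outward}
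d(o,x)\geq d(o,y)+d(y,x)-C\quad\text{for }y\in[x_k,x],
\end{align}
and the same holds with $o'$ in place of $o$. In particular, the exponentials in \eqref{eq:telescope} are bounded for the path $[x_k,x]$, and
$$
|u(x)|^q\leq C(n+1)^q\Big(|u(x_k)|^q+\sum_{(y,y')\subseteq[x_k,x]}|\nabla_ou(y,y')|^q\Big).
$$
A given $x_k$, or a given oriented edge, occurs here for at most $|\Sigma|^n$ points $x\in A_n$. By \eqref{eq:Hardy} and $t<T$ we get
\begin{align}\label{eq:An}
\sum_{x\in A_n}|u(x)|^q\leq C(n+1)^q|\Sigma|^n/t.
\end{align}

Let $(x,y)$ be an edge with $x\in A_n$. Applying \eqref{eq:outward} at the point $x_k$, for both $o$ and $o'$, we see that $(o|o')_x\geq n/\lambda-C$. The numbers $(o|y)_x$ and $(o'|y)_x$ lie in $[0,\lambda]$, so Theorem~\ref{thm:Green}(3) shows that they differ by at most $Ce^{-an/\lambda}$. Since $d(o,y)-d(o,x)=d(x,y)-2(o|y)_x$ and $|z|\leq2t$, it follows that
\begin{align}\label{eq:difference}
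|\nabla_{o'}u(x,y)-\nabla_ou(x,y)|\leq Cte^{-an/\lambda}|u(x)|.
\end{align}
Combining \eqref{eq:An} and \eqref{eq:difference}, we obtain
$$
t^{1-q}\|\nabla_{o'}u-\nabla_ou\|_q^q\leq C\sum_{n\geq0}(n+1)^q|\Sigma|^ne^{-aqn/\lambda}.
$$
The series converges by the choice of $q$. Together with $|u(o')|\leq C$ this proves the lemma.
\end{proof}

\begin{lem}\label{lem:pz}
There are $c\in[2^{-1/2},1)$ and left invariant seminorms $p_z$ on $\C[\Gamma]$, $z\in\Omega$, such that
$$
\kappa(p_z)\leq c,\qquad p_z(\delta_e)\leq C,\qquad|\la\phi_z,f\ra|\leq p_z(f),
$$
and $p_t(\delta_s-\delta_e)\leq Ct^{1/q}$ for $s\in\Sigma$ and $0<t<T$.
\end{lem}
\begin{proof}
Put $u_g=e^{-zd(g,\cdot)}$ and
$$
p_z(f)=\sup_{o\in\Gamma}\Big\|\sum_gf(g)u_g\Big\|_{(o)}.
$$
This is left invariant, and evaluation at $e$ shows that it dominates $\phi_z$. As $\nabla_gu_g=0$, Lemma~\ref{lem:basepoint} gives $p_z(\delta_e)\leq C$. Clarkson's inequality for each $\|\cdot\|_{(o)}$ and Lemma~\ref{lem:basepoint} give
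$$
p_z\Big(\frac{f+g}2\Big)^q+C^{-q}p_z\Big(\frac{f-g}2\Big)^q\leq\frac{p_z(f)^q+p_z(g)^q}2.
$$
So the spaces $E_{p_z}$ have a common modulus of convexity, and $c$ exists. Finally, $\nabla_e(u_s-u_e)=(\nabla_e-\nabla_s)u_s$. Apply \eqref{eq:difference} to the geodesic from $e$ to $s$, for which $|A_n|\leq2|\Sigma|^n$. Since $|u_s|\leq1$, we get $\|\nabla_e(u_s-u_e)\|_q\leq Ct$. Also $|u_s(e)-u_e(e)|\leq Ct$, so $\|u_s-u_e\|_{(e)}^q\leq Ct$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:hyperbolic}}

For $\phi\colon\Gamma\to\C$, let $\|\phi\|_{\mathcal B}$ be the infimum of $p(\delta_e)$ over all left invariant seminorms $p$ with $\kappa(p)\leq c$ and $|\la\phi,\cdot\ra|\leq p$. Let $\mathcal B$ be the space where this is finite. Clearly
$$
\|\phi\|_\infty\leq\|\phi\|_{\mathcal B}\leq\|\phi\|_2.
$$
Suppose that the $p_i$ are left invariant seminorms with $\kappa(p_i)\leq c$, that $a_i=p_i(\delta_e)>0$, and that $A=\sum_ia_i<\infty$. Then $p=(A\sum_ip_i^2/a_i)^{1/2}$ satisfies $\kappa(p)\leq c$, $p\geq\sum_ip_i$ and $p(\delta_e)=A$. So $\|\cdot\|_{\mathcal B}$ is countably subadditive, and $\mathcal B$ is a Banach space.

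By Lemma~\ref{lem:pz}, the map $z\mapsto\phi_z$ is bounded from $\Omega$ to $\mathcal B$. A locally bounded map into a Banach space is holomorphic as soon as its compositions with a separating family of functionals are \cite[Theorem~3.1]{AN}. Using point evaluations, we see that $z\mapsto\phi_z$ is holomorphic. It takes values in $\ell^2(\Gamma)$ on $(T-1,T)$. By the identity theorem, applied modulo the closure of $\ell^2(\Gamma)$ in $\mathcal B$, every $\phi_z$ lies in that closure.

Let $0<\epsilon<1/2$, and choose $t$ with $p_t(\delta_s-\delta_e)\leq\epsilon$ for all $s\in\Sigma$. There are $\chi\in\ell^2(\Gamma)$ and a left invariant seminorm $p'$ with $\kappa(p')\leq c$, $p'(\delta_e)\leq\epsilon$ and $|\la\phi_t-\chi,\cdot\ra|\leq p'$. Define
$$
\nu(f)^2=\inf_{f=f_1+f_2}\big\{p_t(f_1)^2+p'(f_1)^2+\|\chi\|_2^2\|f_2\|_2^2\big\}.
$$
Then $\nu$ is left invariant, $\kappa(\nu)\leq c$ and $\nu\leq\|\chi\|_2\|\cdot\|_2$. In particular, $\nu$ is mixing. We have $\nu(\delta_s-\delta_e)\leq3\epsilon$ for $s\in\Sigma$. Since $|\la\chi,f\ra|\leq\sqrt3\,\nu(f)$ and $|\chi(e)|\geq1-\epsilon$, we also have $\nu(\delta_e)\geq1/4$. Dividing by $\nu(\delta_e)$ and letting $\epsilon\to0$ gives the required sequence. \qed

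\section{Extensions and connected Lie groups}

We now prove Theorems~\ref{thm:extension}, \ref{thm:Lie} and \ref{thm:SL2}, in this order.

\subsection{Extensions}

By Lemma~\ref{lem:sequence} and Proposition~\ref{prop:hyperbolic}, Theorem~\ref{thm:extension} is contained in the next statement. Its second part will be used in Section~\ref{sec:Margulis}.

\begin{prop}\label{prop:extension}
Let $N$ be an open normal subgroup of $G$. If $N$ has a Haagerup sequence and $Q=G/N$ has a $2$-dominated Haagerup sequence, then $G$ has a Haagerup sequence. If $G$ is discrete and the sequence for $N$ is $r$-dominated, then the sequence for $G$ can be taken $r'$-dominated for some $r'>1$.
\end{prop}
\begin{proof}
Choose $c<1$ such that $\kappa\leq c^2$ for all members of the two given sequences. Fix $R>0$ and $0<\epsilon<(1-\sqrt c)/2$. Let $\theta\colon\C[G]\to\C[Q]$ be induced by the quotient map. Pick a member $\nu$ of the sequence for $Q$, and then $D\geq1$, such that
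$$
\nu(\theta(\delta_g-\delta_e))\leq\epsilon\ \text{ for }|g|\leq R,\qquad\nu\leq D\|\cdot\|_2.
$$
Let $m$ and $\eta$ be given by Proposition~\ref{prop:gluing} for $c$, $2D$ and $\epsilon$. Fix $J\geq m^2/\eta^2$, and put $\tau=\min\{1/m,\eta/(D\sqrt m)\}$.

We choose the radii inductively, starting from $R_1=R$. Given $R_j$, take a member $p_j$ of the sequence for $N$ with $p_j(\delta_g-\delta_e)\leq\tau$ for $g\in N$, $|g|\leq R_j$. By the Hahn--Banach theorem there is $\psi_j\colon N\to\C$ with $\psi_j(e)=1$ and $|\la\psi_j,\cdot\ra|\leq p_j$. Then $|\psi_j|\leq1$, and $\psi_j$ vanishes at infinity. So we can choose $R_{j+1}\geq2R_j$ such that, for $g\in N$,
\begin{align}\label{eq:psi}
|\psi_j(g)-1|\leq\tau\ \text{ if }|g|\leq R_j,\qquad|\psi_j(g)|\leq\tau\ \text{ if }|g|>R_{j+1}/2.
\end{align}

Define $M_S$ by \eqref{eq:MS} with $X=G$ and $\mu=\nu\circ\theta$. The dominating seminorm is induced from $N$:
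$$
h(f)^2=\frac1J\sum_{j=1}^J\ \sum_{gN\in Q}\hat p_j\big((g^{-1}f)|_N\big)^2,\qquad(g^{-1}f)(x)=f(gx).
$$
This does not depend on the coset representatives, and it is left invariant. We have $h\leq\|\cdot\|_1$ and $\kappa(h)\leq c$. Each $\hat p_j$ is mixing by Lemma~\ref{lem:mixing}. Since $N$ is open, $h(\delta_g-\delta_e)\to0$ as $g\to e$. As $g\to\infty$, each coordinate of $\delta_g$ in the above $\ell^2$-sum tends weakly to $0$. Hence $h$ is mixing.

Conditions (a) and (b) hold by Lemma~\ref{lem:clusters}. To check (c), let $|S|\leq m$, $f\in\C[S]$, and let $j$ be good for $S$. Writing $f(B)=\sum_{x\in B}f(x)$, we have
\begin{align}\label{eq:cosets}
\sum_{C\in\mathcal P_j(S)}\mu(f1_C)^2\leq D^2\sum_{gN\in Q}\ \sum_{C\in\mathcal P_j(S)}|f(C\cap gN)|^2.
\end{align}
Consider one coset. After a translation we may assume that it is $N$. Let $C_1,\dots,C_l$ be the nonempty sets $C\cap N$, pick $x_i\in C_i$, and define $T\colon\C[N]\to\C^l$ by
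$$
T\delta_y=\big(\psi_j(x_i^{-1}y)\big)_{i=1}^l.
$$
Left invariance of $p_j$ gives $\|Tv\|_\infty\leq p_j(v)$. The $x_i$ are more than $R_{j+1}$ apart, so each $y\in N$ is within $R_{j+1}/2$ of at most one of them. Thus $\|T\delta_y\|_1\leq1+m\tau\leq2$, and Lemma~\ref{lem:hat}(3) gives $\|Tv\|_2\leq\sqrt2\,\hat p_j(v)$. By \eqref{eq:psi}, the $i$th coordinate of $T(f|_N)$ differs from $f(C_i)$ by at most $\tau\|f|_N\|_1$. Therefore
$$
\Big(\sum_i|f(C_i)|^2\Big)^{1/2}\leq\sqrt2\,\hat p_j(f|_N)+\sqrt m\,\tau\|f|_N\|_1.
$$
Insert this in \eqref{eq:cosets}, and apply Minkowski's inequality over the cosets and the good indices. We get $M_S(f)\leq2Dh(f)+\eta\|f\|_1$, which is (c).

Proposition~\ref{prop:gluing} and Lemma~\ref{lem:clusters} now give a left invariant seminorm $p$ with
$$
\kappa(p)\leq\frac{1+\sqrt c}2,\qquad|p(\delta_e)-1|\leq\epsilon,\qquad p(\delta_g-\delta_e)\leq3\epsilon\ \text{ for }|g|\leq R.
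$$
It is mixing by Lemma~\ref{lem:mixing}. Normalizing, and letting $R\to\infty$ and $\epsilon\to0$, we obtain a Haagerup sequence.

In the dominated case, put $r_1=2r/(r+1)$ and $r'=2r_1/(r_1+1)$. By Lemma~\ref{lem:hat}(4) each $\hat p_j$ is bounded by a multiple of $\|\cdot\|_{r_1}$. So is $h$, since $r_1\leq2$. By the same lemma, $p$ is bounded by a multiple of $\|\cdot\|_{r'}$.
\end{proof}

\subsection{Connected Lie groups}

The obstruction in higher rank is the following result.

\begin{thm}[\cite{LS}]\label{thm:LS}
Every affine isometric action on a uniformly convex Banach space of a connected simple Lie group with finite center and real rank at least two has a fixed point.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:Lie}]
Divide $G$ by its solvable radical, then by the center, and then by the compact simple factors. This gives a quotient map $G\to Q_1\times\dots\times Q_k$ with amenable kernel $N$, where the $Q_i$ are the adjoint groups of the noncompact simple factors of the Levi factor.

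(1)$\Rightarrow$(2). Each $Q_i$ has a cocompact lattice $\Gamma_i$ \cite{Bo}, which is hyperbolic because $Q_i$ has real rank one. Let $H_i$ be the preimage of $\Gamma_1\times\dots\times\Gamma_i$ in $G$, with $H_0=N$. The regular representation shows that $N$ has the uniformly convex Haagerup property. Since $H_{i-1}$ is open and normal in $H_i$ with quotient $\Gamma_i$, Theorem~\ref{thm:extension} shows that $H=H_k$ has it too. Let $\pi$ be a representation of $H$ witnessing this, on a separable space $E$.

The space $G/H$ is compact and has an invariant probability measure. Choose a Borel section $\sigma\colon G/H\to G$ with values in a compact set $K$, and put $\alpha(g,x)=\sigma(gx)^{-1}g\sigma(x)\in H$. The induced representation on $L^2(G/H;E)$ is
$$
(\tilde\pi(g)F)(gx)=\pi(\alpha(g,x))F(x).
$$
Note that $\alpha(g,x)\in K^{-1}gK$. So almost invariant vectors of $\pi$, viewed as constant functions, are almost invariant for $\tilde\pi$. For the same reason, the coefficients of $\tilde\pi$ given by simple functions vanish at infinity. Simple functions are dense in $L^2(G/H;E)$ and in its dual $L^2(G/H;E^*)$, so all coefficients vanish at infinity. As $\kappa(L^2(G/H;E))\leq\kappa(E)<1$, Theorem~\ref{thm:renorm} gives (2).

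(2)$\Rightarrow$(3) is Lemma~\ref{lem:sequence}.

(3)$\Rightarrow$(1). A simple factor of real rank at least two would fix a point by Theorem~\ref{thm:LS}. It maps onto some $Q_i$, so it is not relatively compact in $G$. This contradicts properness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:SL2}]
Theorem~\ref{thm:Lie} applies to $\R^2\rtimes\SL(2,\R)$, and properties (2) and (3) pass to closed subgroups. A representation whose coefficients vanish at infinity has no nonzero vector fixed by $\Z^2$.
\end{proof}

\section{The Margulis expanders}\label{sec:Margulis}

A proper action of a group does not by itself give embeddings of its finite quotients, so we apply Proposition~\ref{prop:gluing} a second time. Let $G$ be generated by a finite symmetric set $\Sigma$, with word length $|\cdot|$. For a transitive $G$-set $X$ with its Schreier graph metric, put
$$
X^R=\{x\in X:gx\neq x\text{ whenever }0<|g|\leq R\}.
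$$

\begin{prop}\label{prop:Schreier}
Suppose that $G$ has an $r$-dominated Haagerup sequence for some $1<r\leq2$. There is $c'<1$ such that for every $\epsilon>0$ there is $R$ with the following property. For every transitive $G$-set $X$ there is a seminorm $p$ on $\C[X^R]$ with $\kappa(p)\leq c'$, $p(\delta_x)\leq2$ and
$$
p(\delta_x-\delta_y)\leq\epsilon\ \text{ if }d(x,y)=1,\qquad p(\delta_x-\delta_y)\geq1\ \text{ if }d(x,y)>R.
$$
\end{prop}
\begin{proof}
Let $c<1$ bound $\kappa$ for the given sequence and for $\ell^r$, and put $c'=(1+\sqrt c)/2$. We may assume that $\epsilon<(1-\sqrt c)/2$. Take a member $\nu\leq D\|\cdot\|_r$ of the sequence with $\nu(\delta_s-\delta_e)\leq\epsilon/3$ for $s\in\Sigma$. Let $m,\eta$ be given by Proposition~\ref{prop:gluing} for $c,D,\epsilon/3$. Fix $J\geq m^2/\eta^2$, and set $R_j=2^j$ and $R=3R_J$.

Let $C\subseteq X^R$ have diameter at most $R_J$, and let $x\in C$. For $y\in C$ there is a unique $g_y$ with $|g_y|\leq R_J$ and $g_yy=x$. Define
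$$
\mu(f)=\nu\Big(\sum_{y\in C}f(y)\delta_{g_y}\Big),\qquad f\in\C[C].
$$
Suppose that $x'=bx$ is another point of $C$, with $|b|\leq R_J$ and corresponding elements $g'_y$. Then $(g'_y)^{-1}bg_y$ fixes $y$ and has length at most $R$, so $g'_y=bg_y$. As $\nu$ is left invariant, $\mu(f)$ does not depend on $x$. Taking $x$ in the support of $f$, we see that it does not depend on $C$ either.

The map $y\mapsto g_y$ is injective, so $\mu\leq D\|\cdot\|_r$. Since $r\leq2$, the seminorms \eqref{eq:MS} satisfy $M_S\leq D\|\cdot\|_r$. Proposition~\ref{prop:gluing} with $h=\|\cdot\|_r$ and Lemma~\ref{lem:clusters} now give $p$.
\end{proof}

From now on $G$ is the subgroup of $\Z^2\rtimes\SL(2,\Z)$ generated by the set $\Sigma$ of the introduction, and $X_n=(\Z/n\Z)^2$. The part of $X_n$ which is not covered by Proposition~\ref{prop:Schreier} has polynomial growth.

\begin{lem}\label{lem:growth}
For every $R$ there are $C$ and $k$ such that, for all $n$, every ball of radius $\varrho$ in the subgraph induced on $X_n\setminus X_n^R$ has at most $C(\varrho+1)^k$ points.
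\end{lem}
\begin{proof}
We may ignore finitely many $n$, and so assume that no nontrivial translation of length at most $R$ has a fixed point in $X_n$. Let $g\colon x\mapsto Ax+b$ have length at most $R$, with $A\neq I$. Some row of $A-I$ equals $a\ell$, where $a$ is a nonzero integer and $\ell$ is a primitive integral linear form. On the fixed points of $g$, the form $\ell$ takes at most $|a|$ values modulo $n$. It follows that $X_n\setminus X_n^R$ is covered by lines
$$
\{x_i+sv_i:s\in\Z/n\Z\},\qquad i=1,\dots,l,
$$
where $l$ and the primitive vectors $v_i\in\Z^2$ do not depend on $n$.

Fix $i,j$ and a generator $x\mapsto Ax+b$, and consider the solutions $(s,t)$ of
$$
A(x_i+sv_i)+b=x_j+tv_j.
$$
If $Av_i=\pm v_j$ in $\Z^2$, then $t\mp s$ is the same for all solutions. Otherwise $\Delta=\det(Av_i,v_j)$ is a nonzero integer. Taking the determinant with $v_j$ determines $s\Delta$ modulo $n$, so there are at most $|\Delta|$ solutions. Hence there is a set $\Theta\subseteq\Z/n\Z$, of size at most some $k$ independent of $n$, such that $t\in\pm s+\Theta$ whenever $x_i+sv_i$ and $x_j+tv_j$ are adjacent. A ball of radius $\varrho$ therefore has at most $2l(2\varrho+1)^k$ points.
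\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Margulis}]
The group $\Z^2$ is amenable and $\SL(2,\Z)$ is hyperbolic. By Propositions~\ref{prop:hyperbolic} and~\ref{prop:extension}, their semidirect product has an $r$-dominated Haagerup sequence for some $r>1$. By restriction, so does $G$.

Let $\epsilon=2^{-i}$ with $i\geq1$, and take $R$ and $p$ from Proposition~\ref{prop:Schreier} for $X=X_n$. Put
$$
B=X_n\setminus X_n^R,\qquad B'=X_n\setminus X_n^{R+4/\epsilon}.
$$
Conjugating stabilizers shows that $B'$ contains every point within distance $2/\epsilon$ of $B$. Let $d'\geq d$ be the path metric of the subgraph induced on $B'$, with the value $\infty$ between different components. For $x\in B'$ let $\zeta_x\in\ell^2(B')$ be the unit vector proportional to $e^{-\epsilon d'(x,\cdot)}$. If $x,y\in B'$ are adjacent, then $e^{-2\epsilon}\zeta_x\leq\zeta_y\leq e^{2\epsilon}\zeta_x$, so $\|\zeta_x-\zeta_y\|\leq4\epsilon$. For all $x,y\in B'$,
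$$
\la\zeta_x,\zeta_y\ra\leq e^{-\epsilon d(x,y)/2}\sum_{v\in B'}e^{-\epsilon d'(x,v)/2}.
$$
By Lemma~\ref{lem:growth} there is $\Lambda_i\geq R$, independent of $n$, such that $\la\zeta_x,\zeta_y\ra\leq1/2$ when $d(x,y)>\Lambda_i$.

Consider the $\epsilon$-Lipschitz functions
$$
w=\min\{1,\epsilon d(\cdot,B)\},\qquad w'=\min\{1,\max\{0,2-\epsilon d(\cdot,B)\}\}.
$$
The first vanishes on $B$, the second vanishes off $B'$, and at each point one of them equals $1$. Define
$$
F_{i,n}\colon X_n\to E_p\oplus_2\ell^2(B'),\qquad F_{i,n}(x)=\big(w(x)\delta_x,\,w'(x)\zeta_x\big).
$$
Along an edge the first coordinate changes by at most $3\epsilon$ and the second by at most $5\epsilon$. Suppose that $d(x,y)>\Lambda_i$. If $w(x)=w(y)=1$, the first coordinates are at distance at least $1$. Otherwise $w'$ equals $1$ at one of the two points, say $x$. Pairing with $\zeta_x$ then shows that the second coordinates are at distance at least $1/2$.

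Let $E$ be the $\ell^2$-sum of the target spaces over all $i$ and $n$, so that $\kappa(E)<1$. The maps $F_n(x)=(F_{i,n}(x)-F_{i,n}(0))_{i\geq1}$ from $X_n$ to $E$ are $8$-Lipschitz, and
$$
\|F_n(x)-F_n(y)\|^2\geq\tfrac14\,\#\{i:\Lambda_i<d(x,y)\}.
$$
The right-hand side tends to infinity with $d(x,y)$, uniformly in $n$. Renorming $E$ by Theorem~\ref{thm:renorm} and rescaling the $F_n$ finishes the proof.
\end{proof}

\begin{rem}
Let $G$ be finitely generated, with a finite subnormal series whose factors are amenable or hyperbolic. Let $(G_n)$ be a decreasing sequence of normal subgroups of finite index with trivial intersection. For each $R$ we have $(G/G_n)^R=G/G_n$ for all but finitely many $n$. So the argument above, without Lemma~\ref{lem:growth}, embeds the graphs $G/G_n$ coarsely into a uniformly convex space. This applies to some groups with property (T), such as the cocompact lattices in $\Sp(1,k)$, $k\geq2$.

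By Theorem~\ref{thm:Lie} and \cite{HKL}, the uniformly convex Haagerup property agrees with the AP for connected linear Lie groups. We do not know whether every countable group with the AP has it.
\end{rem}

\begin{thebibliography}{99}

\bibitem{AN} W. Arendt and N. Nikolski, \emph{Vector-valued holomorphic functions revisited}, Math. Z. 234 (2000).

\bibitem{BFGM} U. Bader, A. Furman, T. Gelander and N. Monod, \emph{Property (T) and rigidity for actions on Banach spaces}, Acta Math. 198 (2007).

\bibitem{BL} J. Bergh and J. L\"ofstr\"om, \emph{Interpolation spaces. An introduction}, Springer, 1976.

\bibitem{BHM} S. Blach\`ere, P. Ha\"{\i}ssinsky and P. Mathieu, \emph{Harmonic measures versus quasiconformal measures for hyperbolic groups}, Ann. Sci. \'Ec. Norm. Sup\'er. 44 (2011).

\bibitem{Bo} A. Borel, \emph{Compact Clifford--Klein forms of symmetric spaces}, Topology 2 (1963).

\bibitem{BG} N. Brown and E. Guentner, \emph{Uniform embeddings of bounded geometry spaces into reflexive Banach space}, Proc. Amer. Math. Soc. 133 (2005).

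\bibitem{dCH} J. de Canni\`ere and U. Haagerup, \emph{Multipliers of the Fourier algebras of some simple Lie groups and their discrete subgroups}, Amer. J. Math. 107 (1985).

\bibitem{CTV} Y. de Cornulier, R. Tessera and A. Valette, \emph{Isometric group actions on Banach spaces and representations vanishing at infinity}, Transform. Groups 13 (2008).

\bibitem{En} P. Enflo, \emph{Banach spaces which can be given an equivalent uniformly convex norm}, Israel J. Math. 13 (1972).

\bibitem{GG} O. Gabber and Z. Galil, \emph{Explicit constructions of linear-sized superconcentrators}, J. Comput. System Sci. 22 (1981).

\bibitem{GVZ} C. Gartland, I. Vergara and T. Zheng, \emph{$L_1$ actions and embeddings of property A spaces}, arXiv:2606.17346.

\bibitem{HK} U. Haagerup and S. Knudby, \emph{The weak Haagerup property II: Examples}, Int. Math. Res. Not. (2015), arXiv:1405.5820.

\bibitem{HKL} U. Haagerup, S. Knudby and T. de Laat, \emph{A complete characterization of connected Lie groups with the Approximation Property}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).

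\bibitem{HKr} U. Haagerup and J. Kraus, \emph{Approximation properties for group $C^*$-algebras and group von Neumann algebras}, Trans. Amer. Math. Soc. 344 (1994).

\bibitem{HP} U. Haagerup and A. Przybyszewska, \emph{Proper metrics on locally compact groups, and proper affine isometric actions on Banach spaces}, arXiv:math/0606794.

\bibitem{Ja} R. C. James, \emph{Uniformly non-square Banach spaces}, Ann. of Math. 80 (1964).

\bibitem{Ka} D. Kazhdan, \emph{Connection of the dual space of a group with the structure of its closed subgroups}, Funct. Anal. Appl. 1 (1967).

\bibitem{LS} T. de Laat and M. de la Salle, \emph{Actions of higher rank groups on uniformly convex Banach spaces}, arXiv preprint (2023).

\bibitem{La} V. Lafforgue, \emph{Un renforcement de la propri\'et\'e (T)}, Duke Math. J. 143 (2008).

\bibitem{Ma} G. A. Margulis, \emph{Explicit constructions of expanders}, Problemy Peredachi Informatsii 9 (1973).

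\bibitem{MN} M. Mendel and A. Naor, \emph{Nonlinear spectral calculus and super-expanders}, Publ. Math. Inst. Hautes \'Etudes Sci. 119 (2014).

\bibitem{NS} B. Nica and J. \v{S}pakula, \emph{Strong hyperbolicity}, Groups Geom. Dyn. 10 (2016).

\bibitem{Op} I. Oppenheim, \emph{Banach property (T) for $\SL_n(\Z)$ and its applications}, Invent. Math. 234 (2023).

\bibitem{Oz} N. Ozawa, \emph{Weak amenability of hyperbolic groups}, Groups Geom. Dyn. 2 (2008).

\bibitem{Pi81} G. Pisier, \emph{Remarques sur un r\'esultat non publi\'e de B. Maurey}, S\'eminaire d'Analyse Fonctionnelle 1980--1981, \'Ecole Polytechnique.

\bibitem{Pi10} G. Pisier, \emph{Complex interpolation between Hilbert, Banach and operator spaces}, Mem. Amer. Math. Soc. 208 (2010).

\bibitem{PS} T. Pytlik and R. Szwarc, \emph{An analytic family of uniformly bounded representations of free groups}, Acta Math. 157 (1986).

\bibitem{Yu} G. Yu, \emph{Hyperbolic groups admit proper affine isometric actions on $\ell^p$-spaces}, Geom. Funct. Anal. 15 (2005).

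\end{thebibliography}

\end{document}
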